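# Linear response for the Lorenz attractor and the accuracy of numerically computed climate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a deterministic integrator of order $p$, run with step $h$ up to time $T$, computes averages against the physical measure of the classical Lorenz attractor with error $c\,h^p+O(h^{p+1})+O(T^{-1/2})$. The last term has Gaussian tails over the initial data. This covers Runge–Kutta methods, strictly stable multistep methods and the mr-SAV-BDF2 scheme of Coleman, Han and Wang. As part of the proof we establish linear and quadratic response for the Lorenz attractor. Versions of both results hold for sectional-hyperbolic attractors in every dimension.

## 1. Introduction and results

### 1.1 What was known

Coleman, Han and Wang [1], following Wang [2], show that the invariant measures of their scheme converge along subsequences to *some* invariant measure of the differential equation. A chaotic attractor has many invariant measures. For example, the Dirac mass at an equilibrium is invariant for their scheme at every step size. What one wants to know is whether a typical computed trajectory samples the *physical* measure, and how accurately. In [1] the rate $T^{-1/2}$ is observed but not proved.

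For stochastic equations, errors of the form $h^p+T^{-1/2}$ are well understood [3]. For deterministic chaos, including the Lorenz system, this form is an empirical model [4]. The rigorous results I know require uniform hyperbolicity. They include Reich's analysis by shadowing [5] and Dolgopyat's theorem on perturbations of time-one maps of rapidly mixing Anosov flows [6].

A basic obstacle is the dependence of the physical measure on the vector field. It is differentiable for uniformly hyperbolic flows [7, 8]. For the Lorenz flow and sectional-hyperbolic attractors, continuity was known [9, 10, 11]. Linear response for the Lorenz flow was observed numerically by Reick [12]. Bahsoun and Galatolo [13] prove it for one-dimensional cusp maps, and record that for the flow only continuity is known.

### 1.2 Hypotheses

Let $X$ be a smooth ($C^\infty$) vector field on $\mathbb R^d$, with flow $\varphi_t$ and a compact attracting set $\Lambda$.

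**(H1)** $\Lambda$ is sectional-hyperbolic. That is, its equilibria are hyperbolic, and there is a continuous invariant splitting $E^s\oplus E^{cu}$ over $\Lambda$, with $\dim E^s\ge1$ and $\dim E^{cu}\ge2$, such that $D^s_t=D\varphi_t|E^s_x$ and $D^c_t=D\varphi_t|E^{cu}_x$ satisfy
$$\|D^s_t\|,\quad \|D^s_t\|\,\|(D^c_t)^{-1}\|,\quad \|\wedge^2(D^c_t)^{-1}\|\ \le\ Ce^{-ct}\qquad(x\in\Lambda,\ t\ge0).$$

**(H2)** There is a probability measure $\mu$ such that $T^{-1}\int_0^Tg(\varphi_tx)\,dt\to\mu(g)$ for all continuous $g$ and Lebesgue almost every $x$ in the basin of $\Lambda$.

No mixing is assumed. For an equilibrium $\sigma\in\Lambda$, let $\lambda_i$ be the eigenvalues of $DX(\sigma)|E^{cu}_\sigma$, and put
$$\tau_\sigma=\sum_i\lambda_i>0,\qquad \beta_\sigma=\max\{0,-\min_i\operatorname{Re}\lambda_i\},\qquad r_*=\min_\sigma\frac{\tau_\sigma}{\beta_\sigma}\in(0,\infty].$$
If there are no equilibria, $r_*=\infty$.

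The classical Lorenz system is
$$\dot x=10(y-x),\qquad \dot y=28x-y-xz,\qquad \dot z=xy-\tfrac83z.$$
Its attractor satisfies (H1) by [14, 15] and (H2) by [16]; see also [17]. The relevant eigenvalues at the origin are $(\sqrt{1201}-11)/2$ and $-8/3$, so
$$r_*=3.43\ldots$$

### 1.3 Response

In the next theorem, norms may be taken on any fixed ball containing $\Lambda$ in its interior.

**Theorem A.** *Assume (H1) and (H2), and let $k$ be an integer with $0\le k<r_*$. There are $R\in\mathbb N$ and $\theta>0$ with the following property. For smooth $Z$ with $\varepsilon=\|Z\|_{C^R}$ small, $X+Z$ has an invariant measure $\mu_{X+Z}$ that gives the time averages of almost every point in a fixed neighbourhood of $\Lambda$. Uniformly over smooth $g$ with $\|g\|_{C^R}\le1$:*

1. $\mu_{X+Z}(g)=\mu(g)+O(\varepsilon^\theta|\log\varepsilon|)$.
2. *If $k\ge1$, there are bounded homogeneous polynomials $\mathcal R_j(\cdot,g)$ of degree $j$ such that*
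$$\mu_{X+Z}(g)=\mu(g)+\sum_{j=1}^{k-1}\mathcal R_j(Z,g)+O(\varepsilon^k|\log\varepsilon|).$$
3. *If $k\ge2$, Ruelle's formula holds in the form*
$$\mathcal R_1(Z,g)=\lim_{T\to\infty}\int_0^T\Big(1-\frac tT\Big)\,\mu\big(Z\cdot\nabla(g\circ\varphi_t)\big)\,dt.$$

*For the classical Lorenz attractor one may take $k=3$.*

### 1.4 Numerical methods

We consider methods
$$z^{n+1}=z^n+h\Psi(h,z^n,v^n),\qquad v^{n+1}=\Omega v^n+b(z^n)+h\Phi(h,z^n,v^n),\tag{1}$$
started with $v^0=V_0(h,z^0)$. All functions are smooth for small $h$ on bounded sets, and the matrix $\Omega$ has spectral radius less than one.

The method has *order* $p\ge1$ if, for some smooth $V$, the values $z^n=\varphi_{nh}(z)$ and $v^n=V(h,z^n)$ satisfy the two equations with residuals $O(h^{p+1})$ and $O(h^p)$ respectively. Runge–Kutta methods have this form with no $v$. Strictly stable multistep methods have this form with $v^n$ the list of past difference quotients. Implicit equations are solved by the implicit function theorem at $h=0$.

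**Theorem B.** *Assume (H1) and (H2), and let (1) have order $p$. Let $g$ be smooth, and let $z^0$ have a bounded density with compact support in the basin of $\Lambda$. Put $\bar g_n=\frac1n\sum_{j<n}g(z^j)$ and $T=nh$.*

*For every $M$ there are a modified vector field $X_h=X+h^pX_p+O(h^{p+1})$ and constants $C,c,h_0>0$ such that*
$$\mathbb P\big(|\bar g_n-\mu_{X_h}(g)|>Ch^M+s\big)\le Ce^{-cTs^2}\qquad(h\le h_0,\ T\ge1,\ s\ge0).\tag{2}$$
*The bias $\mu_{X_h}(g)-\mu(g)$ is always $O(h^{c})$. It is $O(h^p|\log h|)$ if $r_*>1$, and $h^p\mathcal R_1(X_p,g)+o(h^p)$ if $r_*>2$. If $r_*>3$, and in particular for the classical Lorenz attractor,*
$$\mathbb P\Big(\big|\bar g_n-\mu(g)-h^p\mathcal R_1(X_p,g)\big|>Ch^{p+1}+s\Big)\le Ce^{-cTs^2}.\tag{3}$$

There is no upper limit on $T$. By Borel–Cantelli, (3) implies that for each fixed $h\le h_0$, almost surely every limit point of $\bar g_n$ lies within $Ch^{p+1}$ of $\mu(g)+h^p\mathcal R_1(X_p,g)$. This justifies Richardson extrapolation of long-time averages.

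The order $h^p$ cannot be improved in general. For Euler's method and $g(z)=z\cdot X(z)$,
$$|z^{n+1}|^2-|z^n|^2=2hg(z^n)+h^2|X(z^n)|^2,$$
so the bias is $-\frac h2\mu(|X|^2)+o(h)$.

The models of [1] have the form $\dot u=X(u)=F-Au-N(u)$, with $A>0$ and $N(u)\cdot u=0$. With $N^n=N(2u^n-u^{n-1})$, the mr-SAV-BDF2 scheme is
$$\frac{3u^{n+1}-4u^n+u^{n-1}}{2h}+Au^{n+1}+q^{n+1}N^n=F,$$
$$\frac{3q^{n+1}-4q^n+q^{n-1}}{2h}+\gamma q^{n+1}-N^n\cdot u^{n+1}=\gamma.$$
We start it with $q^0=q^1=1$ and $u^1=u^0+hV(h,u^0)$, for any smooth $V$.

**Corollary C.** *Suppose $X$ satisfies (H1) and (H2), $\gamma>0$, and $\gamma>\beta_\sigma$ for all $\sigma$. If $u^0$ has a bounded density with compact support in the basin, then Theorem B holds for mr-SAV-BDF2 with $p=2$. The modified field is taken in the variables $(u,q)$.*

The Lorenz system has this form in the variables $u=(x,y,w)$ with $w=z-38$. Take $A=\operatorname{diag}(10,1,8/3)$, $N=(-10y,\,10x+xw,\,-xy)$ and $F=(0,0,-304/3)$. Thus (3) holds for it whenever $\gamma>8/3$.

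These results concern exact arithmetic and smooth observables. They do not cover the Lorenz 96 experiment of [1], for which (H1) is not known.

### 1.5 Method

We use norms of Gouëzel–Liverani type [18], perturbation arguments in the manner of [18, 19], and modified equations and underlying one-step methods [20]. Two ingredients are new.

The first is a Lasota–Yorke inequality for the flow itself that remains valid at equilibria (Proposition 4). It uses no Poincaré section, so no discontinuities appear.

The second is a concentration estimate that survives arbitrary small perturbations of the time-one map (Proposition 7). Such perturbations destroy the invariant flow direction. We prove no spectral gap for them, and use positivity instead.

## 2. Leaves and norms

We may assume that $X$ has compact support. Fix $k$ as in Theorem A, and $\theta\in(0,\frac12]$ with $\theta<r_*$. Put $\bar k=\max(k,1)$ and $\mathcal I=\{\theta\}\cup\{1,\dots,k\}$. Write $r'=r-1$ for integer $r$, and $\theta'=0$. We use the submultiplicative norm $\|\omega\|_{C^m}=\sum_{j\le m}\sup\|D^j\omega\|/j!$.

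### 2.1 The unit of time

Let $c_1=\sup\|DX\|$, and let $c$ be as in (H1). Fix an integer $\ell>2(k+1)c_1/c$ and put $R=\ell+k+6$. Replace $X$ by $T_0X$, and put
$$\nu=e^{-cT_0/2},\qquad \Gamma=2e^{c_1T_0},\qquad b_\sigma=\max\{1,\|(D^c_1(\sigma))^{-1}\|\}.$$
For $T_0$ large, the rescaled field satisfies, for $t\in[1,2]$,
$$\|D^s_t\|\le\tfrac\nu2\le\tfrac18,\qquad \|D^s_t\|\|(D^c_t)^{-1}\|\le\tfrac14,\qquad \|\wedge^2(D_t^c)^{-1}\|\le\tfrac14,\tag{4}$$
$$\|D\varphi_{-1}\|\le\tfrac\Gamma2,\qquad \Gamma^{k+1}\nu^\ell\le\tfrac12,\qquad C_0\sum_\sigma e^{-\tau_\sigma}b_\sigma^{\,r}\le\tfrac14\quad(r\in\mathcal I).\tag{5}$$
The last inequality uses $r<r_*$. The constant $C_0$ arises in (12) below. It depends only on $d,k,\ell$ and the angles of the splitting, and not on $T_0$.

### 2.2 Leaves

Let $\delta,\varepsilon_0>0$ be small. A smooth map $f$ is *admissible* if $\|f-\varphi_t\|_{C^R}\le\varepsilon_0$ for some $t\in[1,2]$. Such a map is a diffeomorphism.

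A *leaf* with base $x\in\Lambda$ and centre $y$, where $|y-x|<\delta$, is a map
$$W(\xi)=y+\delta(\xi+w(\xi)),\qquad \xi\in E^s_x,\ |\xi|\le2.$$
Here $w$ is smooth with values in $E^{cu}_x$, $w(0)=0$, and $\|D^jw\|\le1$ for $1\le j\le\ell+2$. Let $\pi_W(\xi)$ be the projection onto $E^{cu}_x$ along the tangent space of $W$ at $W(\xi)$. A *test function* is a smooth function supported in $\{|\xi|\le\frac12\}$.

**Lemma 1.** *For small $\delta,\varepsilon_0$ the following holds. Let $f$ be admissible and $W$ a leaf. Suppose $f(y')=W(\xi_0)$ with $|\xi_0|\le1$, and $|y'-x'|<\delta$ with $x'\in\Lambda$. Then $f^{-1}(W)$ is a graph over a subset of $E^s_{x'}$, and it contains a leaf $W'$ with base $x'$ and centre $y'$. Define $\kappa,B,J$ by*
$$f\circ W'=W\circ\kappa,\qquad (\pi_W\circ\kappa)\,(Df\circ W')=B\,\pi_{W'},\qquad J=\frac{|\det D\kappa|}{|\det Df\circ W'|}.$$
*Then $\|D^j\kappa\|\le\nu$ for $1\le j\le\ell+2$, $\|\wedge^2B^{-1}\|_{C^\ell}\le\frac12$, and $\|\log J\|_{C^{\ell+1}}\le C$. If $x'=\sigma$ is an equilibrium and $t=1$, then $\|J\|_{C^\ell}\le2e^{-\tau_\sigma}$ and $\|B^{-1}\|_{C^\ell}\le2b_\sigma$.*

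*Proof.* All $o(1)$ terms are uniform as $\delta,\varepsilon_0\to0$. The base of $W$ is $o(1)$-close to $\varphi_t(x')$, so we may identify the two splittings by a linear map $I+o(1)$. On $|v|\le6$, the map
$$v\mapsto\delta^{-1}\big(f^{-1}(W(\xi_0)+\delta v)-y'\big)$$
is $o(1)$-close in $C^{\ell+2}$ to $(D^s_t)^{-1}\oplus(D^c_t)^{-1}$. Hence the stable coordinate along $f^{-1}(W)$ is close to the affine map $\xi\mapsto(D^s_t)^{-1}(\xi-\xi_0)$. It is therefore an embedding, and by (4) its image contains $\{|\xi|\le2\}$.

Inverting it gives
$$\kappa(\xi)=\xi_0+D_t^s\xi+o(1),\qquad w'=(D^c_t)^{-1}\big(w\circ\kappa-w(\xi_0)\big)+o(1)$$
in $C^{\ell+2}$. By (4), $\|D^jw'\|\le\frac14+o(1)$, so $W'$ is a leaf. Finally, in $C^{\ell+1}$ we have $B=D^c_t+o(1)$ and $J=|\det D^s_t|/|\det D\varphi_t(x')|+o(1)$. These give the remaining claims. ∎

Fix such a $\delta$. By Faà di Bruno's formula, composition with $\kappa$ at least halves the seminorm $\sum_{1\le j\le m}\sup\|D^j\omega\|/j!$ for $m\le\ell+2$. In particular, it does not increase $C^m$ norms.

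Put $\chi_\sigma(z)=\chi_0((z-\sigma)/\delta)$ and $\chi=\sum_\sigma\chi_\sigma$. Here $\chi_0$ is a fixed bump function equal to $1$ near $0$. Its support lies in the open unit ball and has stable projections of diameter at most $\frac12$. We take $\delta$ small enough that the $\chi_\sigma$ have disjoint supports.

An attracting set has arbitrarily small compact neighbourhoods $K$ on whose boundary $X$ points strictly inward, namely the sublevel sets of a smooth Lyapunov function. Choose one inside the open $\delta$-neighbourhood of $\Lambda$.

On $\Lambda$ we have $X\in E^{cu}$, because the stable component of $X$ is invariant and bounded in backward time. Thus $|\pi_WX|\ge|X|/2$ at points of $\Lambda$ within $6\delta$ of the base of $W$. Moreover, $X$ does not vanish on $\Lambda\cap\operatorname{supp}(1-\chi)$. So we can choose $K$, a $C^R$-ball $\mathcal U$ of smooth fields around $X$, and $c_0>0$ such that
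$$|\pi_W(\xi)\,Y(W(\xi))|\ge c_0\quad\text{whenever } Y\in\mathcal U,\ W(\xi)\in K\cap\operatorname{supp}(1-\chi).\tag{6}$$

Let $\mathcal D$ be the space of smooth functions supported in $K$. After decreasing $\varepsilon_0$, there are $\rho_*\in\mathcal D$ with $0\le\rho_*\le1$ and a neighbourhood $K^+$ of $K$ that every admissible map sends into $\{\rho_*=1\}$. Shrink $\mathcal U$ so that each flow $\varphi^Y_t$ maps $K$ into itself and is $\varepsilon_0/2$-close to $\varphi_t$ for $t\in[1,2]$. All constants below are uniform in $Y\in\mathcal U$.

### 2.3 Norms

For $\rho\in\mathcal D$ define
$$\|\rho\|_0=\sup_{W,\ \|\psi\|_{C^\ell}\le1}\Big|\int\rho(W(\xi))\,\psi(\xi)\,d\xi\Big|,\qquad \|\rho\|_j=\max_{|\alpha|\le j}\|\partial^\alpha\rho\|_0,$$
where $W$ ranges over leaves and $\psi$ over test functions. Define also
$$\mathcal K(\eta,\rho)=\inf_{\tilde\rho\in\mathcal D}\big(\|\rho-\tilde\rho\|_0+\eta\|\tilde\rho\|_1\big),\qquad \|\rho\|_\theta=\sup_{\eta>0}\eta^{-\theta}\mathcal K(\eta,\rho).$$
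Then $\|\rho\|_0\le\|\rho\|_\theta\le\|\rho\|_1$. A seminorm bounded by both $C\|\rho\|_0$ and $C\eta\|\rho\|_1$ is bounded by $C\eta^\theta\|\rho\|_\theta$. If $\tilde\rho$ attains the infimum within a factor $2$, then $\|\tilde\rho\|_0\le3\|\rho\|_0$.

The transfer operator of $f$ is $L_f\rho=(\rho/|\det Df|)\circ f^{-1}$.

**Lemma 2.** *Let $f_0,\dots,f_{n-1}$ be admissible, and let $P_j\rho=L_{f_j}(e^{G_j}\rho)$ with $G_j$ real and $\|G_j\|_{C^R}\le1$. For each leaf $W$ there are finitely many leaves $W_i$, each obtained by $n$ applications of Lemma 1, such that for all $\rho\in\mathcal D$ and test functions $\psi$,*
$$\int(P_{n-1}\cdots P_0\rho)(W)\,\psi=\sum_i\int\rho(W_i)\,(\psi\circ\kappa_i)\,\zeta_iJ_i.$$
*Here $\kappa_i$ is the composition of the $n$ maps $\kappa$, the $\zeta_i$ are test functions, and $J_i>0$. With $C$ independent of $n$,*
$$\|\zeta_i\|_{C^{\ell+1}}\le C,\qquad \|J_i\|_{C^{\ell+1}}\le CJ_i(0),\qquad \sum_iJ_i(0)\le C\|P_{n-2}\cdots P_1\rho_*\|_0.$$
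*The last product is the identity if $n\le2$. In particular,*
$$\|P_{n-1}\cdots P_0\|_{0\to0}\le C\|P_{n-2}\cdots P_1\rho_*\|_0.\tag{7}$$

*Proof.* Let $f=f_{n-1}\circ\dots\circ f_0$ and $E=K\cap f^{-1}W(\{|\xi|\le\frac12\})$. Orbits of points of $E$ stay in $K$. By Lemma 1, each point of $E$ is therefore the centre of a leaf contained in $f^{-1}(W)$. These leaves are charts on $f^{-1}(W)$ with uniformly smooth transition maps.

Take a maximal separated subset of $E$ in the intrinsic metric, at a small fixed scale, and let $W_i$ be the leaves centred at its points. Bump functions in these charts have bounded overlap. They give a nonnegative partition of unity $\zeta_i$ on $E$ with uniformly bounded derivatives.

Changing variables gives the identity. The function $J_i$ is the product, along the orbit, of the one-step factors $J$ and the weights $e^{G_j}$. Each composition with a map $\kappa$ halves the derivative seminorm, so the derivatives of $\log J_i$ are bounded by a geometric series.

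For a small fixed $c_2$, the sets $W_i(\{|\xi|\le c_2\})$ are disjoint and lie in $K^+$. Hence
$$\sum_iJ_i(0)\le C\int_{|\xi|\le1}(P_{n-1}\cdots P_01_{K^+})(W)\,d\xi.$$
For $n=1$ this is bounded. For $n\ge2$, use $P_01_{K^+}\le C\rho_*$ and
$$\int_{|\xi|\le1}(P_{n-1}\rho)(W)\,d\xi\le C\|\rho\|_0\qquad(0\le\rho\in\mathcal D).$$
The latter follows from the same decomposition for a single step, with $\{|\xi|\le1\}$ in place of $\{|\xi|\le\frac12\}$. That decomposition has a bounded number of leaves. ∎

Let $m_\eta$ be a standard mollifier supported in the ball of radius $\eta$.

**Lemma 3.**

(a) *The operators $L_f$, for admissible $f$, are uniformly bounded in $\|\cdot\|_\theta$ and in $\|\cdot\|_j$ for $j\le\bar k$. Multiplication by $\omega$ has norm at most $C\|\omega\|_{C^{\ell+\bar k}}$. Also $|\int\rho g\,dx|\le C\|g\|_{C^\ell}\|\rho\|_0$.*

(b) *For $r\in\mathcal I$ and $\eta<\delta$,*
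$$\|\rho\|_{r'}\le C\eta^\theta\|\rho\|_r+C\|m_\eta*\rho\|_{C^{r'}}\le C\eta^\theta\|\rho\|_r+C_\eta\min\{\|\rho\|_0,\|\rho\|_{L^1}\}.\tag{8}$$
*The unit ball of $\|\cdot\|_\theta$ is totally bounded in $\|\cdot\|_0$.*

(c) *Let $f_e$, $0\le e\le\varepsilon$, be admissible maps, with $f_e(x)-x$ smooth and bounded in $C^R$ jointly in $(e,x)$. Then $\|\partial_e^iL_{f_e}\rho\|_j\le C\|\rho\|_{i+j}$ for $i+j\le\bar k$, and*
$$\|(L_{f_\varepsilon}-L_{f_0})\rho\|_0\le C\varepsilon^\theta\|\rho\|_\theta.\tag{9}$$

*Proof.* (a) The operator bounds follow from (7), the chain and product rules, and the definition of $\mathcal K$. For the last claim, use a partition of unity, parallel flat leaves and Fubini's theorem.

(b) Let $W$ have base $x$ and centre $y$. Choose $|v|\le\eta$ so that the ball $B(y+v,\eta)$ lies in $B(x,\delta)$. Every translate of $W$ with centre in the convex set $B(x,\delta)$ is a leaf. Therefore
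$$\int\big[\rho(W)-(m_\eta*\rho)(W+v)\big]\psi$$
is bounded by both $2\|\rho\|_0$ and $C\eta\|\rho\|_1$. Applying this to $\rho$ and its derivatives gives the first inequality. The second follows from (a). Total boundedness follows from (8) and the Arzelà–Ascoli theorem applied to $m_\eta*\rho$.

(c) Differentiating the formula for $L_{f_e}$ shows that $\partial_e^iL_{f_e}$ is $L_{f_e}$ composed with a differential operator of order $i$. Its coefficients are bounded in $C^{R-i-1}$, which gives the first claim. The left side of (9) is then bounded by both $C\|\rho\|_0$ and $C\varepsilon\|\rho\|_1$. ∎

## 3. A Lasota–Yorke inequality valid at equilibria

For $Y\in\mathcal U$, let $L_t$ be the transfer operator of $\varphi^Y_t$. Its generator is $\mathcal A\rho=-\operatorname{div}(Y\rho)$. Put
$$|\rho|_j=\|\rho\|_j+\|\mathcal A\rho\|_j,\qquad M_n=\max_{0\le m\le n}\|L_m\rho_*\|_0.$$
The norm $|\cdot|_j$ controls one extra derivative, in the flow direction only. Both $L_1$ and multiplication by smooth functions are bounded in it.

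**Proposition 4.** *For $r\in\mathcal I$ and $n\ge1$, with $C$ independent of $n$,*
$$\|L_n\rho\|_r\le C2^{-\theta n}M_n\|\rho\|_r+C_n|\rho|_{r'}.\tag{10}$$

*Proof.* **Step 1: top-order terms.** Let $1\le j\le\bar k$, and let $\omega$ be $\chi_\sigma$ or $1-\chi$. For coordinate vectors $e_1,\dots,e_j$, put $v_l=(D\varphi_n^Y)^{-1}e_l$. By the chain rule,
$$\partial_{e_1}\cdots\partial_{e_j}L_n(\omega\rho)=L_n\big(\omega\,D^j\rho[v_1,\dots,v_j]\big)$$
up to terms of $\|\cdot\|_0$-norm at most $C_n\|\rho\|_{j-1}$. Test the main term on a leaf $W$ against $\psi$ with $\|\psi\|_{C^\ell}\le1$. We get a sum of integrals
$$I=\int D^j\rho(W')[v_1,\dots,v_j]\,(\psi\circ\kappa)\,U\,d\xi,$$
where $\|D\kappa\|\le\nu^n$, and the test function $U$ contains the cutoffs and the Jacobian.

Suppose that, wherever $W'(\xi)\in K\cap\operatorname{supp}\omega$, we have a decomposition
$$v_l=v_l^\parallel+\alpha_lY+v_l^\perp.$$
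Suppose also that $v_l^\parallel$ is tangent to $W'$, that $|v_l^\parallel|,|v_l^\perp|\le C\Gamma^n$, and that $v_l^\parallel,\alpha_l,v_l^\perp$ have $C^{\ell+1}$ norms at most $C_n$. We claim
$$|I|\le C\|U\|_{C^\ell}\Big(2^{-n}+\prod_l\|v_l^\perp\|_{C^\ell}\Big)\|\rho\|_j+C_n\|U\|_{C^{\ell+1}}|\rho|_{j-1},\tag{11}$$
where $|\rho|_{j-1}$ can be replaced by $\|\rho\|_{j-1}$ if all $\alpha_l$ vanish.

Expand $I$ multilinearly. The term containing only the $v_l^\perp$ is bounded directly from the definition of $\|\rho\|_j$. A term containing $Y$ is bounded by the last term of (11), since $D^j\rho[Y,\cdot]$ differs from $-D^{j-1}\mathcal A\rho$ by derivatives of $\rho$ of order below $j$.

Each remaining term contains some $v_l^\parallel$. Write $\psi=\psi_\eta+(\psi-\psi_\eta)$, where $\psi_\eta$ is a mollification. For $\psi_\eta$, integrate the tangential derivative by parts. This gives the bound $C_{n,\eta}\|U\|_{C^{\ell+1}}\|\rho\|_{j-1}$.

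The derivatives of $\psi-\psi_\eta$ of order below $\ell$ are $O(\eta)$, and those of order $\ell$ are bounded. After composition with $\kappa$, each derivative of order $\ell$ carries $\ell$ factors $D\kappa$. So this part is at most
$$\|U\|_{C^\ell}\big(C\Gamma^{jn}\nu^{\ell n}+C_n\eta\big)\|\rho\|_j.$$
Use (5) and choose $\eta$ in terms of $n$. This proves (11).

**Step 2: near the equilibria.** Put $\mathcal S_\sigma\rho=L_1(\chi_\sigma\rho)$ and $\mathcal S=\sum_\sigma\mathcal S_\sigma$. Apply Lemma 1 with base $\sigma$. The preimage of $W$ is a single graph, so the part of it in $\operatorname{supp}\chi_\sigma$ lies in $W'(\{|\xi|\le\frac12\})$ for one leaf $W'$. There is thus just one integral, with $U=(\chi_\sigma\circ W')J$.

Take $\alpha_l=0$, $v_l^\perp=\pi_{W'}v_l=B^{-1}(\pi_W\circ\kappa)e_l$, and $v_l^\parallel=v_l-v_l^\perp$. Lemma 1 and (11) give
$$\|\mathcal S_\sigma\rho\|_j\le C_0e^{-\tau_\sigma}b_\sigma^{\,j}\|\rho\|_j+C\|\rho\|_{j-1}\qquad(0\le j\le\bar k),\tag{12}$$
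with no last term when $j=0$. The $C^\ell$ norms of $\chi_\sigma\circ W'$ and of the projections do not depend on $\delta$ or $T_0$. Hence $C_0$ has the dependence stated after (5).

Applying (12) with $j=0,1$ to a nearly optimal decomposition of $\rho$ gives
$$\mathcal K(\eta,\mathcal S_\sigma\rho)\le2C_0e^{-\tau_\sigma}\mathcal K(b_\sigma\eta,\rho)+C\min(\eta,1)\|\rho\|_0.$$
By (5), $\|\mathcal S\rho\|_r\le\frac12\|\rho\|_r+C\|\rho\|_{r'}$ for every $r\in\mathcal I$. Therefore
$$\|\mathcal S^m\rho\|_r\le2^{-m}\|\rho\|_r+C_m\|\rho\|_{r'}.\tag{13}$$

**Step 3: orbits that start away from the equilibria.** Put $\mathcal T_n\rho=L_n((1-\chi)\rho)$. These orbits may later pass arbitrarily close to an equilibrium.

Let $W'=W_i$ be a leaf from Lemma 2, and let $B$ now denote the product of the $n$ normal maps from Lemma 1. Put $\bar Y=\pi_{W'}Y$ and $\bar v=\pi_{W'}v_l$. Since $D\varphi^Y_n\,Y=Y\circ\varphi^Y_n$,
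$$\bar Y\wedge\bar v=(\wedge^2B^{-1})\big[(\pi_WY\wedge\pi_We_l)\circ\kappa_i\big].$$
Each of the $n$ factors of $\wedge^2B^{-1}$ has $C^\ell$ norm at most $\frac12$, however close the orbit comes to an equilibrium. Hence $\|\bar Y\wedge\bar v\|_{C^\ell}\le C2^{-n}$.

Let $\vartheta$ be a smooth function with $\vartheta(s)=1/s$ for $s\ge c_0^2$. Set
$$\alpha_l=\vartheta(|\bar Y|^2)\langle\bar Y,\bar v\rangle,\qquad v_l^\perp=\vartheta(|\bar Y|^2)\big(|\bar Y|^2\bar v-\langle\bar Y,\bar v\rangle\bar Y\big),\qquad v_l^\parallel=(I-\pi_{W'})(v_l-\alpha_lY).$$
By (6), this is a decomposition of the kind required in Step 1. The bracket in $v_l^\perp$ is the contraction of $\bar Y\wedge\bar v$ with $\bar Y$, so $\|v_l^\perp\|_{C^\ell}\le C2^{-n}$. Summing (11) over the leaves, with $\sum_iJ_i(0)\le CM_n$, gives
$$\|\mathcal T_n\rho\|_0\le CM_n\|\rho\|_0,\qquad \|\mathcal T_n\rho\|_j\le C2^{-n}M_n\|\rho\|_j+C_n|\rho|_{j-1}\quad(1\le j\le\bar k).\tag{14}$$

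We deduce
$$\|\mathcal T_nL_1\rho\|_r\le C2^{-\theta n}M_n\|\rho\|_r+C_n|\rho|_{r'}\qquad(r\in\mathcal I).\tag{15}$$
Only the case $r=\theta$ needs proof, and only values $\eta\le1$ in the definition of the norm. Let $H=\eta^{-1/2}\int_1^{1+\sqrt\eta}L_t\,dt$. This operator is uniformly bounded in $\|\cdot\|_0$ and $\|\cdot\|_1$. Since $\partial_tL_t=\mathcal AL_t=L_t\mathcal A$,
$$\|(L_1-H)\rho\|_0\le C\sqrt\eta\,|\rho|_0,\qquad |H\tilde\rho|_0\le C\eta^{-1/2}\|\tilde\rho\|_0.$$
Choose $\tilde\rho$ nearly optimal for $\mathcal K(2^{-n}\eta,\rho)$, and approximate $\mathcal T_nL_1\rho$ by $\mathcal T_nH\tilde\rho$. By (14),
$$\mathcal K(\eta,\mathcal T_nL_1\rho)\le CM_n\mathcal K(2^{-n}\eta,\rho)+C_n\sqrt\eta\,|\rho|_0.$$
Since $\theta\le\frac12$, this proves (15).

**Step 4: conclusion.** Iterating $L_n=\mathcal T_n+L_{n-1}\mathcal S$ gives
$$L_{n+1}=\sum_{m=0}^{n-1}\mathcal T_{n-m}L_1(\chi L_1)^m+L_1(\chi L_1)^n.$$
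For $m\ge1$ we have $(\chi L_1)^m=\chi\mathcal S^{m-1}L_1$. Apply (13) and (15), and use $\sum_m2^{-\theta(n-m)}2^{-m}\le C2^{-\theta n}$. ∎

## 4. Uniform bounds and a spectral gap

Let $\|g\|_{C^R}\le2$, and put
$$S_t=\int_0^tg\circ\varphi_s^Y\,ds,\qquad L^a_t\rho=L_t(e^{aS_t}\rho).$$
This is a semigroup with generator $\mathcal A+ag$.

**Proposition 5.** *After shrinking $\mathcal U$, for all small real $a$,*
$$\|L_n^a\rho_*\|_\theta\le C\max_{m\le n}\int L^a_m\rho_*\,dx.\tag{16}$$
*In particular, $M_n\le C$, and $\|L_t\|_{0\to0}\le C$ for $t\ge1$.*

*Proof.* Put $x_n=\|L^a_n\rho_*\|_\theta$ and $I_n=\int L^a_n\rho_*\,dx$. The generator commutes with the semigroup. So (7), (8) and positivity give
$$|L^a_{n+2}\rho_*|_0\le C\|L^a_n\rho_*\|_0\le C\eta^\theta x_n+C_\eta I_n.$$
Fix $n_0$, and take $a$ so small that $\|aS_t\|_{C^R}\le1$ for $t\le n_0$. Apply (10) with $n_0$ steps to $e^{aS_{n_0}}L^a_{n+2}\rho_*$, and choose $\eta$ small. With $C$ independent of $n_0$, we get
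$$x_{n+n_0+2}\le\big(C2^{-\theta n_0}M_{n_0}+\tfrac14\big)x_n+C_{n_0}I_n.\tag{17}$$

First take $Y=X$ and $a=0$, so that $I_n$ is constant. Let $P=\limsup n^{-1}\log M_n\in[0,\infty)$. Suppose $P>0$, and choose $P'$ with $\max(0,P-\theta\log2)<P'<P$. For large $n_0$, the bracket in (17) is below $e^{P'(n_0+2)}$. Then $x_n=O(e^{P'n})$, which contradicts $M_n\le\max_{m\le n}x_m$. Hence $P=0$.

We can therefore fix $n_0$ so that the bracket is below $\frac12$ for $Y=X$. By (9), $M_{n_0}$ is continuous in $Y$, so the same holds for $Y$ near $X$. Now (17) gives (16). The last assertions follow from (16) with $a=0$, together with (7). ∎

For a large fixed integer $n_1$, put
$$Q=Q_Y=\int_{n_1+1}^{n_1+2}L_t\,dt.$$
Then $Q^m=\int p_m(t)L_t\,dt$, where $p_m$ is the density of a sum of $m$ independent uniform variables on $[n_1+1,n_1+2]$. Let $\mathcal B^r$ be the completion of $\mathcal D$ in $\|\cdot\|_r$. We pass from stronger to weaker completions, and to distributions, by the canonical continuous maps.

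**Proposition 6.** *After shrinking $\mathcal U$, each $Y\in\mathcal U$ has an invariant probability measure $\mu_Y$, represented in $\mathcal B^r$ for every $r\in\mathcal I$, such that*
$$\Big\|Q_Y^m\rho-\mu_Y\int\rho\,dx\Big\|_r\le Ce^{-cm}\|\rho\|_r.\tag{18}$$

*Proof.* We have $\mathcal A\int_1^2L_t\,dt=L_2-L_1$. So for $n_1$ large, (10) and (8) give
$$\|Q\rho\|_r\le\tfrac14\|\rho\|_r+C\|\rho\|_{r'}\le\tfrac12\|\rho\|_r+C\|\rho\|_0.\tag{19}$$

Take $Y=X$, and let $\rho\in\mathcal D$ have integral zero. For $t\ge1$ we have $|L_t\rho|_0\le C|\rho|_0$. By (10), $\|L_t\rho\|_\theta$ is therefore bounded for $t\ge1$. The averages $\mathcal C_T\rho=T^{-1}\int_1^{1+T}L_t\rho\,dt$ are bounded in $L^1$ and tend weakly to zero by (H2). Thus $m_\eta*\mathcal C_T\rho\to0$ uniformly, and (8) gives
$$\|\mathcal C_T\rho\|_0\to0.\tag{20}$$

The density $p_m$ is unimodal and $\sup p_m\to0$. Hence $\|p_m-p_m(\cdot-t)\|_{L^1}\le2t\sup p_m\to0$. It follows that $\|Q^m(\rho-\mathcal C_T\rho)\|_0\to0$ for each fixed $T$. Combined with (20) and Proposition 5, this gives $\|Q_X^m\rho\|_0\to0$. By total boundedness, the convergence is uniform over all $\rho$ with integral zero and $\|\rho\|_\theta\le1$.

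Iterating (19) gives
$$\|Q_Y^m\rho\|_r\le2^{-m}\|\rho\|_r+C\sum_{i<m}2^{-(m-i)}\|Q_Y^i\rho\|_0.$$
For $Y=X$, $\int\rho=0$ and a large fixed $m$, the right side is at most $\frac14\|\rho\|_r$. By (9), it is at most $\frac12\|\rho\|_r$ for $Y$ near $X$.

Since $Q_Y$ preserves integrals, (18) follows with $\mu_Y=\lim_mQ_Y^m\rho_*/\int\rho_*$. This limit is a probability measure. It is invariant because $L_t$ commutes with $Q_Y$. ∎

## 5. Concentration under perturbation, and Theorem A

**Proposition 7.** *Let $Y\in\mathcal U$, $\|g\|_{C^R}\le1$, and $G=\int_0^1g\circ\varphi_s^Y\,ds-\mu_Y(g)$. Let $f_0,f_1,\dots$ be any smooth maps with $\|f_j-\varphi_1^Y\|_{C^R}\le\varepsilon\le\varepsilon_0/2$, and put $x_{j+1}=f_j(x_j)$. For $0\le\rho\in\mathcal D$, $a\in\mathbb R$ and $n\ge1$,*
$$\int\exp\Big(a\sum_{j<n}G(x_j)\Big)\rho(x_0)\,dx_0\le C\|\rho\|_0\,e^{Cn(a^2+\varepsilon^\theta)}.\tag{21}$$
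*Consequently, for $s\ge0$,*
$$(\rho\,dx_0)\Big\{\Big|\frac1n\sum_{j<n}G(x_j)\Big|>C\varepsilon^{\theta/2}+s\Big\}\le C\|\rho\|_0\,e^{-cns^2}.\tag{22}$$

*Proof.* Subtract a constant from $g$ so that $\mu_Y(g)=0$. Since $G$ is bounded, it suffices to prove (21) for small $|a|$.

*The unperturbed flow.* The family $Q^a=\int_{n_1+1}^{n_1+2}L^a_t\,dt$ is analytic in $a$ on the complexification of $\mathcal B^\theta$, uniformly in $Y$ and $g$. By (18) and analytic perturbation theory, it has a simple leading eigenvalue $\lambda(a)$, with
$$\lambda(0)=1,\qquad \lambda'(0)=\int_{n_1+1}^{n_1+2}\mu_Y(S_t)\,dt=0.$$
Hence $\|(Q^a)^m\|_{\theta\to\theta}\le Ce^{Ca^2m}$.

Given $n$, put $m=\lfloor n/(n_1+\frac32)\rfloor$. Then $\int|t-n|\,p_m(t)\,dt\le C\sqrt n$. By Jensen's inequality,
$$\int(Q^a)^m\rho_*\,dx=\int\rho_*\int p_m(t)e^{aS_t}\,dt\,dx\ge e^{-C|a|\sqrt n}\int L_n^a\rho_*\,dx.$$
Since $|a|\sqrt n\le1+a^2n$, (16) gives
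$$\|L_n^a\rho_*\|_\theta\le Ce^{C_1a^2n}.\tag{23}$$

*The perturbation.* Put $P_j\rho=L_{f_j}(e^{aG}\rho)$. Let $y_n$ be the supremum of $\|P_{n-1}\cdots P_0\|_{0\to0}$ over all allowed sequences of maps, with $y_0=1$. We have the telescoping identity
$$P_n\cdots P_1\rho_*=L^a_n\rho_*+\sum_{m<n}P_n\cdots P_{m+2}\,(P_{m+1}-L_1^a)\,L^a_m\rho_*.$$
In this identity the strong norm is needed only for the unperturbed densities $L^a_m\rho_*$. The positivity estimate (7) then recovers the operator norm from the single function $\rho_*$. Together with (9) and (23), it gives
$$y_{n+2}\le Ce^{C_1a^2n}+C\varepsilon^\theta\sum_{m<n}y_{n-1-m}\,e^{C_1a^2m}.$$
The discrete Gronwall inequality, applied to $y_ne^{-C_1a^2n}$, gives $y_n\le Ce^{Cn(a^2+\varepsilon^\theta)}$.

The left side of (21) equals $\int P_{n-1}\cdots P_0\rho\,dx$, which is at most $Cy_n\|\rho\|_0$. This proves (21). Markov's inequality, optimized over $a$, gives (22). ∎

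**Proof of Theorem A.** Take $\varepsilon=0$ and $\rho=\rho_*$ in (22). Apply Borel–Cantelli to a countable dense set of observables. This shows that $\mu_Y$ gives the time averages of almost every point of $\{\rho_*=1\}$, which is a neighbourhood of $\Lambda$. In particular, $\mu_X=\mu$.

Let $Y=X+Z$. Suppose $\tilde\mu\in\mathcal B^\theta$ has mass one and bounded norm. By (18) and Proposition 5, for every $m$,
$$\|\mu_Y-\tilde\mu\|_0\le Ce^{-cm}+Cm\,\|Q_Y\tilde\mu-\tilde\mu\|_0.\tag{24}$$
We take $m$ to be a large multiple of $|\log\varepsilon|$. With $\tilde\mu=\mu$, (9) and (24) prove part 1.

Now let $k\ge1$, and put $Q^{(i)}=\frac1{i!}\partial_e^iQ_{X+eZ}|_{e=0}$. This is a homogeneous polynomial of degree $i$ in $Z$. By Lemma 3(c), it maps $\mathcal B^{j+i}$ to $\mathcal B^j$ with norm $O(\varepsilon^i)$. For $i\ge1$, its range has mass zero. Define $\mu^{(0)}=\mu$ and
$$\mu^{(j)}=(I-Q_X)^{-1}\sum_{i=1}^jQ^{(i)}\mu^{(j-i)}\qquad(1\le j<k).$$
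The inverse is taken on the mass-zero subspace of $\mathcal B^{k-j}$, where it exists by (18). By induction, $\|\mu^{(j)}\|_{k-j}\le C\varepsilon^j$.

For $\tilde\mu=\sum_{j<k}\mu^{(j)}$, the definition gives
$$Q_Y\tilde\mu-\tilde\mu=\sum_{j<k}\Big(Q_Y-\sum_{i<k-j}Q^{(i)}\Big)\mu^{(j)}.$$
By Taylor's theorem and Lemma 3(c), this is $O(\varepsilon^k)$ in $\|\cdot\|_0$. Now (24) proves part 2, with $\mathcal R_j(Z,g)=\mu^{(j)}(g)$.

For part 3, differentiate $\mu_{X+eZ}(g\circ\varphi_t^{X+eZ})=\mu_{X+eZ}(g)$ at $e=0$. Variation of constants and the invariance of $\mu$ give
$$(L_t\mu^{(1)})(g)+\int_0^t\mu\big(Z\cdot\nabla(g\circ\varphi_s)\big)\,ds=\mu^{(1)}(g).$$
Average over $t\in[1,1+T]$. By density, (20) extends to $\mu^{(1)}$, so the first term tends to zero. ∎

## 6. Proof of Theorem B

Choose a norm in which $\|\Omega\|<1$. Take a large ball containing a neighbourhood of $\Lambda$ and of all forward orbits from the support of $z^0$. Cut off $\Psi,b,\Phi,V_0$ for $z$ outside this ball, and cut off $\Psi,\Phi$ for large $v$.

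For small $h$, the sequence $v^n$ is bounded in terms of $b$, $V_0$ and $\Omega$ alone. We shall see that $z^n$ stays in the ball. So the cutoffs do not affect the trajectories.

**Step 1: the modified equation.** Fix an integer $\bar M\ge\max(p,2M/\theta)$. We seek $X_h=\sum_{i\le\bar M}h^iX_i$ and $V^*=\sum_{i\le\bar M}h^iV^{(i)}$ such that, in every $C^m$ norm,
$$\varphi_h^{X_h}=\mathrm{id}+h\Psi(h,\cdot,V^*)+O(h^{\bar M+2}),$$
$$V^*\circ\varphi_h^{X_h}=\Omega V^*+b+h\Phi(h,\cdot,V^*)+O(h^{\bar M+1}).\tag{25}$$
Compare powers of $h$. The second equation determines $(I-\Omega)V^{(i)}$ from earlier coefficients, and the first then determines $X_i$. So the coefficients exist and are unique.

By uniqueness and the order condition, $X_0=X$ and $X_1=\dots=X_{p-1}=0$ on the ball. We use $X_0$ as the compactly supported version of $X$ in Section 2. The change of time unit made there only rescales $h$ and $T$.

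**Step 2: reduction to one-step maps.** Starting from $V_0$, define
$$\Theta_n=\mathrm{id}+h\Psi(h,\cdot,V_n),\qquad V_{n+1}\circ\Theta_n=\Omega V_n+b+h\Phi(h,\cdot,V_n).$$
Then $v^n=V_n(z^n)$ and $z^{n+1}=\Theta_n(z^n)$.

If $\|V_n\|_{C^{R+1}}\le D$, then $\Theta_n^{\pm1}=\mathrm{id}+O_D(h)$ in $C^{R+1}$, and
$$\|V_{n+1}\|_{C^{R+1}}\le\|\Omega\|D+\|b\|_{C^{R+1}}+C_Dh.$$
For $D$ large and $h$ small, the bound $D$ therefore holds for all $n$.

Put $\Delta_n=\|V_n-V^*\|_{C^R}$. Subtracting (25) gives
$$\|\Theta_n-\varphi_h^{X_h}\|_{C^R}\le Ch\Delta_n+Ch^{\bar M+2},\qquad \Delta_{n+1}\le(\|\Omega\|+Ch)\Delta_n+Ch^{\bar M+1}.$$
Hence $\Delta_n\le C\lambda^n+Ch^{\bar M+1}$ for some fixed $\lambda<1$.

Let $m=\lfloor1/h\rfloor$ and $Y=mhX_h$. For small $h$ we have $Y\in\mathcal U$, and $\mu_Y=\mu_{X_h}$ because the two fields differ by a constant factor. Compositions of $O(1/h)$ maps of the form $\mathrm{id}+O(h)$ are bounded in $C^{R+1}$. By telescoping, the block maps $f_j=\Theta_{(j+1)m-1}\circ\dots\circ\Theta_{jm}$ satisfy
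$$\|f_j-\varphi_1^Y\|_{C^R}\le Ch^{\bar M+1}\qquad(j\ge1).\tag{26}$$
The same estimate holds for partial blocks. For the first block the error is $O(h)$.

**Step 3: the observable.** Let $\mathsf B_i$ be the Bernoulli numbers, defined by $x/(e^x-1)=\sum_i\mathsf B_ix^i/i!$. Put
$$\tilde g=\sum_{i\le\bar M}\frac{\mathsf B_i}{i!}(hX_h\cdot\nabla)^ig.$$
Taylor's theorem gives $h^{-1}\int_0^h\tilde g\circ\varphi_s^{X_h}\,ds=g+O(h^{\bar M+1})$. Invariance gives $\mu_{X_h}(\tilde g)=\mu_{X_h}(g)$. For $j\ge1$, it follows that
$$\frac1m\sum_{i<m}g(z^{jm+i})=\int_0^1\tilde g(\varphi_s^Yz^{jm})\,ds+O(h^{\bar M+1}).\tag{27}$$

**Step 4: conclusion.** Choose $j_0\ge1$ so that $\varphi_{j_0}$ maps the support of $z^0$ into the interior of $\{\rho_*=1\}$. As $h\to0$, the diffeomorphism $z^0\mapsto z^{j_0m}$ converges to $\varphi_{j_0}$ in $C^1$. So the law of $z^{j_0m}$ is at most $C\rho_*\,dx$. All later block endpoints lie in $K$, and the trajectory stays in the large ball.

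Apply (22) to a fixed multiple of $\tilde g$ and to the maps (26), with $\varepsilon=Ch^{\bar M+1}$. Note that $\varepsilon^{\theta/2}\le Ch^M$. The first $j_0$ blocks and the last incomplete block change $\bar g_n$ by $O(1/T)$. By (27), we obtain (2) with an extra $C/T$ in the threshold.

This extra term can be absorbed into $s$. Indeed, if $s\le2C/T$, then $Ts^2$ is bounded and (2) holds trivially for a larger constant.

The statements about the bias follow from Theorem A with $Z=X_h-X$. When $r_*>3$, taking $k=3$ gives
$$\mu_{X_h}(g)=\mu(g)+h^p\mathcal R_1(X_p,g)+O(h^{p+1}+h^{2p}).$$
Together with (2) for $M=p+1$, this proves (3). ∎

## 7. Proof of Corollary C

Put $z=(u,q)$ and $v^n=(z^n-z^{n-1})/h$. The BDF2 difference quotient equals $(3v^{n+1}-v^n)/2$. By the implicit function theorem, the scheme has the form (1), starting at index $1$, with $\Omega=\frac13I$. It has order two for the augmented field
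$$\hat X(u,q)=\big(X(u)-(q-1)N(u),\ -\gamma(q-1)\big).$$
This field has the attracting set $\Lambda\times\{1\}$. We check (H1) and (H2) for it, and then treat the initial law, which is concentrated on $\{q=1\}$.

**(H1).** The uniform growth rate of a continuous subadditive cocycle over a compact flow is the supremum of its growth rates over ergodic measures [21]. Apply this to $\log\|(D^c_t)^{-1}\|$.

At an equilibrium the rate is at most $\beta_\sigma$. For any other ergodic measure, the flow direction has exponent zero, and sectional expansion makes the other exponents in $E^{cu}$ positive. So the rate is zero. By the assumption on $\gamma$,
$$e^{-\gamma t}\|(D^c_t)^{-1}\|\le Ce^{-ct}.$$

Write $N=N^s+N^{cu}$ on $\Lambda$, and define the continuous field
$$\omega(x)=\int_0^\infty e^{-\gamma t}(D^c_t)^{-1}N^{cu}(\varphi_tx)\,dt.$$
By variation of constants, the linearized augmented flow sends $(\omega(x),1)$ to
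$$e^{-\gamma t}\big(\omega(\varphi_tx),1\big)-\Big(\int_0^te^{-\gamma s}D^s_{t-s}N^s(\varphi_sx)\,ds,\ 0\Big).$$
Thus $\hat E^s=E^s\oplus\mathbb R(\omega,1)$ is invariant and exponentially contracted. It is dominated by $\hat E^{cu}=E^{cu}\times\{0\}$: in the integral, use
$$\|(D^c_t(x))^{-1}\|\le\|(D^c_s(x))^{-1}\|\,\|(D^c_{t-s}(\varphi_sx))^{-1}\|.$$
Sectional expansion and $r_*$ are unchanged, and the equilibria remain hyperbolic.

**(H2).** Fix $q(0)$. From time $j$ onward, the time-one maps of the $u$-equation are $Ce^{-\gamma j}$-close to $\varphi_1$ near $K$. Let $E_j$ be the set of $u(0)$ whose trajectory stays in $\{\rho_*=1\}$ from time $j$ onward. These sets increase with $j$, and they cover the slice of the basin.

The map $u(0)\mapsto u(j)$ is a diffeomorphism onto its image. By (22) for $X$ and Borel–Cantelli, for almost every point of $E_j$, all limits of the time averages of $g$ lie within $Ce^{-\gamma j\theta/2}$ of $\mu(g)$. Let $j\to\infty$, use a countable dense set of $g$, and apply Fubini's theorem. This proves (H2) with the measure $\mu\otimes\delta_1$.

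**The initial law.** We now use the leaves, norms and function $\rho_*$ associated with $\hat X$. In Step 4 of Section 6, the law of $z^{j_0m}$ lies on a graph $q=1+\varpi_h(u)$ with $\|\varpi_h\|_{C^1}\to0$, and it has a bounded density in $u$. It is therefore dominated by the weak limit, as $\eta\to0$, of
$$\rho_\eta=C\rho_*(u,q)\,m_\eta\big(q-1-\varpi_h(u)\big),$$
where $m_\eta$ is now a one-dimensional mollifier.

Since $\hat E^{cu}\subset\{dq=0\}$, the coordinate $q$ is an affine function of $\xi$ on every leaf, with gradient of size at least $c\delta$. For small $h$, the function $q-\varpi_h(u)$ therefore has derivative at least $c\delta/2$ in a fixed direction of each leaf. Integrating first in that direction gives $\|\rho_\eta\|_0\le C$, uniformly in $\eta$ and $h$.

The exponential in (21) is continuous in $x_0$, so (21) passes to the weak limit. Hence (22) holds for the law of $z^{j_0m}$, and the rest of Section 6 applies unchanged. ∎
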